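# Ramanujan covers of hyperbolic surfaces and graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every sufficiently large genus there is a closed hyperbolic surface with $\lambda_1>1/4$. More generally, every closed orientable hyperbolic surface has covers of every large degree with no new eigenvalue in $[0,1/4]$. The same method gives two-sided Ramanujan covers of every large degree for every finite connected graph with at least two independent cycles, regular or not.

## 1. Introduction

The Ramanujan problem asks whether a large compact space can have a spectral gap at least as good as that of its universal cover. For regular graphs, Huang and Yau [HY] gave an affirmative answer for polynomially growing degrees by proving Tracy–Widom universality. Huang, McKenzie and Yau [HMY] did so for fixed degree, and a deterministic construction is given in [O]. Two other basic cases have remained open.

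**Surfaces.** Closed hyperbolic surfaces of genus $g\to\infty$ satisfy $\lambda_1\le 1/4+o(1)$ [Hu]. Hide and Magee [HM] constructed surfaces with $\lambda_1\ge 1/4-o(1)$; see also [LM, AM, MPvH]. The best known bound is $1/4-O(g^{-c})$, due to Hide, Macera and Thomas [HMT]. The existence of arbitrarily large surfaces with gap at least $1/4$ would follow from Selberg's eigenvalue conjecture, and is recorded as open in [HP].

**Covers of a given graph.** Let $\rho$ be the spectral radius of the universal cover. Interlacing families give covers whose new eigenvalues are at most $\rho$ [MSS, HPS], which controls both ends of the spectrum for bipartite graphs. For general graphs, random covers give the two-sided bound $\rho+o(1)$ [BC].

Here an eigenvalue of a cover is *new* if it has an eigenfunction summing to zero on every fibre. Throughout the paper,
$$\varepsilon=10^{-6},\qquad \gamma=n^{-1/3+\varepsilon},\qquad \kappa=n^{-2/3+3\varepsilon}.$$

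**Theorem 1.** *Let $S$ be a closed orientable hyperbolic surface. For every sufficiently large $n$, $S$ has a connected cover of degree $n$ all of whose new Laplace eigenvalues are at least $\frac14+n^{-2/3+\varepsilon}$.*

The Bolza surface is arithmetic, has genus 2, and has $\lambda_1>3$ [J]. Its covers give the following.

**Corollary.** *In every sufficiently large genus $g$ there is a closed arithmetic hyperbolic surface with $\lambda_1\ge\frac14+g^{-2/3+\varepsilon}$.*

**Theorem 2.** *Let $H$ be a finite connected graph with at least two independent cycles. For every sufficiently large $n$, $H$ has a cover of degree $n$ all of whose new adjacency eigenvalues $\mu$ satisfy $|\mu|\le\rho-n^{-2/3+\varepsilon}$.*

Some lower bound on $n$ is needed, since the Bilu–Linial conjecture on double covers is false [X]. The margin in both theorems exceeds the Tracy–Widom scale $n^{-2/3}$. Our covers come from a biased distribution, and we make no claim about uniformly random covers.

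Both theorems follow from one result about free groups. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms and for word length, and $\|\cdot\|$ for operator norms. Let $F$ be free and $\mathsf a=\sum_g a_gg$, with real $r\times r$ coefficients satisfying $a_{g^{-1}}=a_g^T$. On any right $F$-set $\Omega$ this defines the form
$$\mathsf a(f)=\sum_{x\in\Omega}\sum_g\langle f(x),a_gf(xg)\rangle .$$

**Theorem 3.** *There is $\delta_0>0$ such that the following holds for all large $n$. Suppose that the rank of $F$, the dimension $r$, the number of terms of $\mathsf a$, their word lengths, and all $\|a_g\|$ are at most $n^{\delta_0}$. Suppose that $\mathsf a$ is positive and invertible on $\ell^2(F;\mathbb R^r)$, and that its inverse $\sum_g G(g)g$ satisfies*
$$\sum_g(1-t)^{|g|}|G(g)|^2\le\frac{n^{\delta_0}}{t+\gamma}\qquad(0\le t\le1).\tag{1}$$
*Then $F$ has an action on $n$ points such that $\mathsf a(f)\ge n^{-2/3+5\varepsilon/2}|f|^2$ whenever $\sum_xf(x)=0$.*

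**Method.** We build the action one edge at a time and follow the scattering matrix between the unpaired half-edges. Sequential exposure and biased switchings also appear, for regular graphs, in [O]. Our process is matrix-valued and needs no entrywise local law. Its key feature is an explicit bias that moves every nearly critical mode in the favourable direction (Lemma 11).

As in [LM], we pass from surface groups to free groups using Baumslag's homomorphisms [B]. We show that the spectral loss in this passage is superpolynomially small (Lemma 4).

Sections 2 and 3 deduce Theorems 1 and 2. Sections 4–8 prove Theorem 3.

## 2. Surfaces

In this section constants may depend on $S$.

### 2.1 A free quotient with a thin kernel

Write the genus-two surface group as $\Gamma_2=F*_{\langle c\rangle}F'$, where $F=\langle x,y\rangle$, $F'=\langle x',y'\rangle$ and $c=[x,y]=[x',y']$. Let $k=\lceil\log^2n\rceil$. Let $\varphi:\Gamma_2\to F$ be the identity on $F$ and send $x',y'$ to $c^kxc^{-k},c^kyc^{-k}$.

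If $S=\Gamma\backslash\mathbb H$ has genus $g$, identify $\Gamma$ with the kernel of the map $\Gamma_2\to\mathbb Z/(g-1)$ sending $x'$ to $1$ and the other generators to $0$. Then $F\subset\Gamma$. Put $N=\Gamma\cap\ker\varphi$. Fix $o\in\mathbb H$ and write $l(\alpha)=d(o,\alpha o)$.

**Lemma 4.** *For large $n$, $\ \sum_{\alpha\in N\setminus\{1\}}e^{-(1+\gamma)l(\alpha)/2}\le\gamma^2$.*

*Proof.* Call the axes in $\mathbb H$ of the groups $\Gamma\cap h\langle c\rangle h^{-1}$, $h\in\Gamma_2$, *walls*. They form finitely many $\Gamma$-orbits.

*Step 1: if $1\ne\alpha\in N$, then $[o,\alpha o]$ stays within bounded distance of some wall for a length at least $c_0k$.*

Cut a geodesic word for $\alpha$ in $\Gamma_2$ into the fewest consecutive pieces representing elements of $F\cup F'$. There are $p\ge2$ pieces, since $\varphi$ is injective on each factor. By minimality the factors alternate and no piece lies in $\langle c\rangle$. Both factors are retracts of $\Gamma_2$ under maps that do not increase word length. We may therefore take each piece to be a reduced word in its factor. Erasing primes gives words $h_i\in F\setminus\langle c\rangle$ with
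$$c^{e_0}h_1c^{e_1}\cdots h_pc^{e_p}=1,\qquad e_1,\dots,e_{p-1}=\pm k.$$

Let $\mathcal A_0$ be the axis of $c$ in the Cayley tree of $F$. Put $v_i=c^{e_0}h_1\cdots h_i$ and $\mathcal A_i=v_i\mathcal A_0$. Consecutive lines are distinct, so their projections to each other have bounded diameter.

For some $0<i<p$, the projections of $\mathcal A_{i-1}$ and $\mathcal A_{i+1}$ to $\mathcal A_i$ meet. Otherwise, by induction, the projection of $\mathcal A_0$ to $\mathcal A_i$ would lie in that of $\mathcal A_{i-1}$ for every $i\ge1$, contradicting $\mathcal A_p=\mathcal A_0$.

The points $v_i$ and $v_ic^{e_i}$ are $4k$ apart on $\mathcal A_i$. Hence $h_i$ or $h_{i+1}$ contains a subword $c^{\pm j}$ with $j\ge k/2-C$. The Morse lemma, applied to a $\Gamma$-equivariant quasi-isometry $\Gamma_2\to\mathbb H$, proves Step 1.

*Step 2: decomposing geodesics.*

Fix a large constant $C_1$. Call a geodesic segment *bad* if it has length $c_0k/4$ and lies within $C_1$ of a wall. Call it *good* if it has no bad subsegment. Let $\mathcal G$, respectively $\mathcal B$, be the set of $\alpha\in\Gamma$ such that a good, respectively bad, segment joins the closed balls of radius $\operatorname{diam}S$ about $o$ and $\alpha o$. Only boundedly many walls pass near $o$, so $\#\mathcal B\le C$.

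The map $\varphi$ is injective on $\mathcal G$. Indeed, if $\alpha\ne\alpha'$ had the same image, then $[\alpha o,\alpha'o]$ would follow a wall for length $c_0k$. By thinness of triangles and convexity, one of the two good segments would stay within $C_1$ of that wall for length $c_0k/2-C$, a contradiction.

Cut $[o,\alpha o]$ by repeatedly taking the first bad subsegment, and round the cut points to orbit points. This writes $\alpha$ as an alternating product of $j+1$ elements of $\mathcal G$ and $j$ elements of $\mathcal B$, whose lengths sum to at most $l(\alpha)+Cj$. If $1\ne\alpha\in N$, then $j\ge1$.

*Step 3: summing.*

In the regular representation of $F$, put $\mathfrak g=\sum_{\alpha\in\mathcal G}e^{-(1+\gamma)l(\alpha)/2}\varphi(\alpha)$, and define $\mathfrak b$ likewise from $\mathcal B$. Then $\|\mathfrak b\|\le Ce^{-c_0k/8}$.

Haagerup's inequality [Ha] bounds the convolution norm of a function supported in the ball of radius $u$ in $F$ by $(u+1)^{3/2}$ times its $\ell^2$ norm. The shell $i\le l(\alpha)<i+1$ has at most $Ce^i$ elements, and their images have length at most $Ck(i+1)$. By injectivity, $\|\mathfrak g\|\le Ck^{3/2}\gamma^{-5/2}$.

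The sum in the lemma is thus at most $\sum_{j\ge1}C^j\|\mathfrak g\|^{j+1}\|\mathfrak b\|^j$. This decays faster than any power of $n$. ∎

### 2.2 The Green function of the free cover

Let $\hat S=N\backslash\mathbb H$. If a Fuchsian group has critical exponent at most $s$, where $s\ge1/2$, the spectrum of the quotient lies in $[s(1-s),\infty)$ [S]. Hence $\Delta\ge\frac14-\frac{\gamma^2}4$ on $\hat S$. Put $\lambda=\frac14-\gamma^2$, and let $\hat G$ be the kernel of $(\Delta-\lambda)^{-1}$ on $\hat S$. We claim that
$$\int_{\hat S}e^{-t\,d(x,y)}\hat G(x,y)^2\,dy\le\frac C{t+\gamma}\qquad(0\le t\le1).\tag{2}$$

Let $k_\gamma$ be the kernel of $(\Delta-\lambda)^{-1}$ on $\mathbb H$. It is a positive decreasing function of the distance $d$, bounded by $C(1+\log_+\frac1d)e^{-(1/2+\gamma)d}$. For $y$ in the Dirichlet domain $\mathcal D$ of $N$ centred at $x$,
$$\hat G(x,y)=k_\gamma(x,y)+\sum_{\alpha\in N\setminus\{1\}}k_\gamma(x,\alpha y).$$
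The first term satisfies (2) by direct integration. It is also the largest term, so the square of the remainder is at most $\sum_{\alpha\ne\alpha'}k_\gamma(x,\alpha y)k_\gamma(x,\alpha'y)$, with $\alpha,\alpha'\in N$. The integral of this over $\mathcal D$ is
$$\sum_{\alpha\ne1}(k_\gamma*k_\gamma)(x,\alpha x)\le\frac4{3\gamma^2}\sum_{\alpha\ne1}k_{\gamma/2}(x,\alpha x)\le C,$$
by the resolvent identity, Lemma 4 and normality of $N$. This proves (2).

### 2.3 Proof of Theorem 1

Fix a smooth triangulation of $S$ and subdivide it uniformly to mesh $h=\lceil n^{\delta_0/10}\rceil^{-1}$. On any cover of $S$, let $V$ be the space of square-integrable continuous piecewise polynomials of the fixed degree $p=\lceil10/\delta_0\rceil$. The surface $S$ has $r=O(h^{-2})$ interpolation nodes. We use three standard facts [C], which hold uniformly over covers.

- On each small triangle, the $L^2$ norm of $v\in V$ is comparable to $h$ times the norm of its nodal values.
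- Evaluation at a node is given on $V$ by integration against a function $\psi$, supported on one small triangle, with $\|\psi\|_1\le C$ and $\|\psi\|_2\le C/h$.
- Nodal interpolation $\mathcal I$ satisfies $\|f-\mathcal If\|_{H^1}\le Ch^p\|f\|_{H^{p+1}}$. For $f$ in the spectral subspace $[0,1]$ of $\Delta$, this is at most $C\|f\|_2/n$.

An $F$-set defines a cover of $S$ through $\varphi$, and the $F$-set $F$ gives $\hat S$. In nodal coordinates, the form $\mathsf e(v)=\int(|\nabla v|^2-\lambda v^2)$ on $V$ is a form $\mathsf a$ as in Theorem 3. It has $O(1)$ terms, of norm $O(1)$ and word length $O(k)$. It is positive and invertible on $\ell^2(F)$.

To verify (1), work on $\hat S$. For $\psi\in L^2$, splitting the spectrum at 1 gives
$$\operatorname{dist}_{H^1}\big((\Delta-\lambda)^{-1}\psi,V\big)\le C(1+\gamma^{-2}/n)\|\psi\|_2\le C\|\psi\|_2 .$$
Let $u=(\Delta-\lambda)^{-1}\psi$, let $u_h$ be its $\mathsf e$-orthogonal projection to $V$, and put $w=u-u_h$. Then $\mathsf e(w)\le C\|\psi\|_2^2$, and
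$$\|w\|_2^2=\mathsf e\big(w,(\Delta-\lambda)^{-1}w\big)\le C\,\mathsf e(w)^{1/2}\|w\|_2 .$$
So $\|w\|_2\le C\|\psi\|_2$.

When $\psi$ represents evaluation at a node of the identity sheet, the nodal values of $u_h$ form a column of $\mathsf a^{-1}$. Points of the sheet $g\in F$ lie within $C(|g|+1)$ of $o$, because $F\subset\Gamma$ and $\varphi|_F$ is the identity. Apply (2) and Minkowski's inequality to $u$, use the bound on $w$, and sum over the $r$ columns. The left side of (1) is then at most $Ch^{-6}/(t+\gamma)$, as required.

Take the cover given by Theorem 3. Let $f$ be a normalized new eigenfunction with eigenvalue $\mu\le1$. The nodal vector of $\mathcal If$ has zero sum and norm at least 1. Hence
$$\mu-\lambda+O(1/n)=\mathsf e(\mathcal If)\ge n^{-2/3+5\varepsilon/2}.$$
Since $\gamma^2=n^{-2/3+2\varepsilon}$, this proves the bound. In particular 0 is not a new eigenvalue, so the cover is connected. ∎

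## 3. Graphs: proof of Theorem 2

In this section constants may depend on $H$. A spanning tree represents the adjacency operators of covers of $H$ by one matrix-valued element $A$ over $F=\pi_1(H)$. For $\rho<z\le\rho+1$, let $G_z=(z-A)^{-1}$ on the universal cover.

For an oriented edge $e$, let $\zeta_e(z)>0$ be the Green function, at the head of $e$, of the subtree beyond $e$. Write $e\to e'$ for a nonbacktracking step. The standard tree recursions are
$$\zeta_e^{-1}=z-\sum_{e\to e'}\zeta_{e'},\qquad G_z(x,y)=G_z(x,x)\prod_{e\in[x,y]}\zeta_e,\qquad G_z(x,x)^{-1}=\zeta_{\bar e}^{-1}-\zeta_e,$$
where in the last formula $e$ leaves $x$.

On oriented edges of the 2-core of $H$ we have $1/z\le\zeta_e\le z$, and the matrix $B_z(e,e')=\mathbf 1_{e\to e'}\zeta_{e'}^2$ is irreducible. Let $\beta(z)$ be its spectral radius. The row sums of $B_z^l$ are uniformly comparable to $\beta(z)^l$. Since $G_z(x,\cdot)\in\ell^2$, we have $\beta(z)<1$, and in the limit $\beta(\rho)\le1$.

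The values $G_z(x,x)$ are comparable for different $x$. If they diverged as $z\downarrow\rho$, then $\zeta_e\zeta_{\bar e}=1$ on the core in the limit. Any cycle would have $\prod\zeta_e\ge1$ in one of its orientations. It defines a proper submatrix of the irreducible matrix $B_\rho$, so $\beta(\rho)>1$, a contradiction. Thus all $G_z(x,x)$, and hence all $\zeta_e$, are bounded.

The derivative $-\zeta_e'$ is the squared norm of the subtree Green function. On the core it is at least $c/(1-\beta)$. Hence $-\beta'\ge c/(1-\beta)$, and $1-\beta(z)\ge c\sqrt{z-\rho}$. A nonbacktracking path takes boundedly many steps outside the core. So for $z=\rho+\gamma^2$,
$$\sum_{y:\,d(x,y)=l}G_z(x,y)^2\le C(1-c\gamma)^l .$$
The entries of $(z+A)^{-1}$ on the tree have the same absolute values. Word length and tree distance are comparable, so $\mathsf a=(z-A)\oplus(z+A)$ satisfies (1). Theorem 3 gives $z-|\mu|\ge n^{-2/3+5\varepsilon/2}$ for every new eigenvalue $\mu$. ∎

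## 4. Reduction to a matching theorem

Let $J$ be a symmetric $r\times r$ matrix with $J^2=1$. We consider real symmetric block matrices $X=(X_{ij})$ with $r\times r$ blocks, indexed by a set $I$ of $m$ *stubs*. An $r\times r$ matrix also denotes the corresponding constant block-diagonal matrix. We write $\operatorname{tr}$ for the trace of a block and $\operatorname{Tr}$ for the full trace.

Let $\Theta$ be the projection onto constant vectors. For an involution $\pi$ of $I$, let $P_\pi$ have blocks $J$ at the positions $(i,\pi(i))$ and zeros elsewhere. Define two self-adjoint, completely positive maps on $r\times r$ matrices:
$$\mathbf JZ=JZJ,\qquad \mathbf W^XZ=\frac1m\sum_{i,j}X_{ij}ZX_{ji}.$$
For $X\ge-1$ put
$$\mathsf q_X(f)=\sup_g\big\{2\langle f,g\rangle-\langle g,(1+X)g\rangle\big\}-\tfrac12|f|^2 .$$
When $X>-1$ this equals $\langle f,(1+X)^{-1}f\rangle-\frac12|f|^2$.

**Theorem 5.** *There is $\delta>0$ such that the following holds for large $n$, with $R=n^\delta$ and $r\le R$. Let $X^\circ$ be a symmetric block circulant matrix on $\mathbb Z/n$ with zero diagonal blocks, at most $R$ nonzero blocks per row, and $R^{-1}\le1+X^\circ\le R$. Put $\mathbf W=\mathbf W^{X^\circ}$. Assume that for $0\le t\le1$ the series*
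$$\mathbf A_t=\sum_{l\ge0}(1-t)^l(\mathbf{JW})^l$$
*converges, with $\|\mathbf A_t\|\le R/(t+\gamma)$. Then there is an involution $\pi$ such that $\mathsf q_{X^\circ+\kappa}(f)\ge0$ whenever $P_\pi f=f$ and $\Theta f=0$.*

**Proof of Theorem 3 from Theorem 5.** Write $R_0$ for any quantity $n^{C\delta_0}$ with $C$ absolute. We choose $\delta_0$ much smaller than $\delta$ and $\varepsilon$.

*Linearization.* Take a reduced word $g\ne1$ of length $l$ in the support of $\mathsf a$, and a point $x\in\Omega$. Place new variables $y_1,\dots,y_l$ on the successive edges of the path from $x$ to $xg$. Put $y_0=-\frac12a_g^Tf(x)$ and $y_{l+1}=f(xg)$. Replace $\langle f(x),a_gf(xg)\rangle$ by
$$(l+1)\sum_{i=0}^l|y_i-y_{i+1}|^2-|y_0|^2-|y_{l+1}|^2 .$$
The minimum of this expression is the original term, attained by linear interpolation $y=\mathcal Lf$. So the new form is $\tilde{\mathsf a}(f,y)=\mathsf a(f)+\mathsf b(y-\mathcal Lf)$, where $\mathsf b$ has one block per path and $R_0^{-1}\le\mathsf b\le R_0$.

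Let $s$ range over the generators and their inverses. Collect the variables on the edge from $x$ to $xs$ into a vector $y_{x,s}=y_{xs,s^{-1}}$, in a space $V_s=V_{s^{-1}}$. Put $y_x=(y_{x,s})_s$. Then $\tilde{\mathsf a}=\sum_x\mathsf c(f(x),y_x)$ for a single form $\mathsf c$.

*The tree.* For $\Omega=F$, the inverse of $\tilde{\mathsf a}$ is
$$\tilde G=\tbinom{1}{\mathcal L}\,\mathsf a^{-1}\tbinom{1}{\mathcal L}^{T}+(0\oplus\mathsf b^{-1}).$$
For each edge $e$, (1) therefore gives
$$\sum_{e'}(1-t)^{d(e,e')}|\tilde G(e,e')|^2\le\frac{R_0}{t+\gamma}.\tag{3}$$
This is direct for $t\le n^{-\delta_0}$, and follows by monotonicity for larger $t$. Also $\tilde G\ge R_0^{-1}$, because $\tilde{\mathsf a}\le R_0$. Change coordinates in each $V_s$ so that $\tilde G(e,e)=1$.

Let $1+\mathsf X$ be the compression of $\tilde G$ to the edges at one vertex. Then $\mathsf X$ has zero diagonal blocks and $R_0^{-1}\le1+\mathsf X\le R_0$. The variables on any one edge separate the form $\tilde{\mathsf a}$. By the Schur complement formula, $\tilde G(e,e')$ is the product of the blocks of $\mathsf X$ along the path from $e$ to $e'$.

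The $f$-block of $\mathsf c$ is at least $\|G(1)\|^{-1}\ge R_0^{-1}$. Put $\hat{\mathsf c}(y)=\min_f\mathsf c(f,y)$. Let $D_s$ be the form on $V_s$ obtained by minimizing over the whole branch beyond the edge $s$. Then
$$(1+\mathsf X)^{-1}=\hat{\mathsf c}+\bigoplus_sD_s,\qquad D_s+D_{s^{-1}}=\tilde G(e,e)^{-1}=1 .$$
Consequently, on every finite $F$-set,
$$\sum_x\hat{\mathsf c}(y_x)=\sum_x\big\langle y_x,\big((1+\mathsf X)^{-1}-\tfrac12\big)y_x\big\rangle.\tag{4}$$

*One involution.* Choose distinct integers $n_s$ with $n_{s^{-1}}=-n_s$ and $|n_s|\le\operatorname{rank}F$. An involution $\pi$ of $\mathbb Z/n$ defines an action of $F$ by
$$xs=\pi(x+n_s)+n_s .$$
Give each stub the space $\bigoplus_sV_s$, and let $J$ interchange the summands $s$ and $s^{-1}$. Store $y_{x,s}$ in component $s$ of stub $x+n_s$. The condition $y_{x,s}=y_{xs,s^{-1}}$ becomes $P_\pi y=y$. The direct sum of $n$ copies of $\mathsf X$ becomes a block circulant matrix $X^\circ$ with zero diagonal blocks.

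If $Z=\bigoplus_s Z_s$, then $\mathbf WZ=\bigoplus_s\sum_u\mathsf X_{su}Z_u\mathsf X_{us}$. Thus $\operatorname{tr}\big((\mathbf{JW})^l1\big)$ is the sum of $|\tilde G(e_0,e_l)|^2$ over nonbacktracking paths $e_0,\dots,e_l$ modulo translation. Complete positivity and (3) give the required bound on $\mathbf A_t$.

Apply Theorem 5. Since $(1+\mathsf X)^{-1}-(1+\mathsf X+\kappa)^{-1}\ge\kappa/R_0$, the sum (4) is at least $\kappa|y|^2/R_0$ for zero-sum $y$. Completing the square in $f$ gives $\tilde{\mathsf a}(f,y)\ge\kappa|f|^2/R_0$. For zero-sum $f$, take $y=\mathcal Lf$. ∎

## 5. The pairing process

### 5.1 Algebraic steps

Call $X$ a *state* if $X\ge-1$ and $X\Theta=\Theta J$. The second condition says that every block row sums to $J$. Call a state *solvable* if $\mathsf q_X\ge0$ on the fixed space of some $P_\pi$. If $X\le\tilde X$ and $\tilde X$ is solvable, so is $X$. To prove Theorem 5 it suffices to solve the initial state
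$$(1-\Theta)(X^\circ+\kappa)+\Theta J .$$

**Lemma 6 (pairing two stubs).** *Let $X$ be a state, $E=\{a,b\}$, and $I'=I\setminus E$. Suppose $\|X_{EE}\|<1$. Put*
$$P=\begin{pmatrix}0&J\\J&0\end{pmatrix},\qquad K=(P-X_{EE})^{-1},\qquad X'=X_{I'I'}+X_{I'E}KX_{EI'} .$$
*Then $X'$ is a state. If it is solvable, so is $X$.*

*Proof.* If $h=Xg$ and $h_E=Pg_E$, then $h_{I'}=X'g_{I'}$. Taking $g$ constant gives the row sums of $X'$.

Suppose first that $X>-1$. We have $\langle f,(1+X)^{-1}f\rangle\ge\langle f_E,(1+X_{EE})^{-1}f_E\rangle$, so $\mathsf q_X(f)+\frac12|f_{I'}|^2$ is positive definite. Fix $f_{I'}$ and minimize $\mathsf q_X$ subject to $Pf_E=f_E$.

Write $f=g+h$ with $h=Xg$. Then $\mathsf q_X(f)=\frac12(|g|^2-|h|^2)$, and the gradient of $\mathsf q_X$ is $g-h$. At the minimum, $(g+h)_E$ is fixed by $P$ and $(g-h)_E$ is negated by $P$, so $h_E=Pg_E$. Hence $f_{I'}=(1+X')g_{I'}$ and $|h_E|=|g_E|$. It follows that $X'>-1$ and that the minimum is $\mathsf q_{X'}(f_{I'})$.

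In general, apply this to $X+u$ and let $u\downarrow0$. Monotonicity and lower semicontinuity of $\mathsf q$ in $X$ give $\mathsf q_X(f)\ge\mathsf q_{X'}(f_{I'})$ whenever $Pf_E=f_E$. ∎

**Lemma 7 (completion).** *There is $c>0$ such that every state with $m\ge4$ and $|X|^4\le cm$ is solvable.*

*Proof.* Let $\pi$ be a uniformly random involution with at most one fixed point. For scalar zero-sum unit vectors $x,y$,
$$\mathbb E\Big(\sum_ax_ay_{\pi(a)}\Big)^2\le C/m .$$
Indeed, the fixed point and the terms using the same pair twice contribute $O(1/m)$. Two disjoint pairs have a constant probability $O(m^{-2})$, and the sum over four distinct indices is $O(1)$ by inclusion–exclusion.

Expand $X_0=(1-\Theta)X$ in eigenvectors. This gives $\mathbb E|X_0P_\pi X_0|^2\le C|X|^4/m$. So $\|(P_\pi X_0)^2\|<1$ for some $\pi$, and then $P_\pi-sX_0$ is invertible for $0\le s\le1$.

For $s<1$, the form $\mathsf q_{sX_0}$ on the fixed space of $P_\pi$ is degenerate only if $sX_0g=P_\pi g$ for some $g\ne0$, as in the previous proof. It is positive at $s=0$, so it remains positive. Letting $s\uparrow1$ gives $\mathsf q_X\ge0$ on zero-sum fixed vectors. On constant fixed vectors $\mathsf q_X$ vanishes, and $\Theta$ commutes with $X$ and $P_\pi$. ∎

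### 5.2 Conventions and the deterministic flow

Let $\eta=n^{-\varepsilon/5}$ and $\Lambda=n^{\delta'}$. Choose $\delta'$ sufficiently small, and then $\delta$ sufficiently small in terms of $\delta'$. Write
$$x\prec y\ \text{ if }\ |x|\le R^Cy,\qquad\qquad x\lesssim y\ \text{ or }\ x=O(y)\ \text{ if }\ |x|\le\Lambda^Cy .$$
Here $C$ is absolute and independent of $\delta,\delta'$. Thus the powers of $R$ that occur are negligible against $\Lambda^{1/100}$, and the powers of $\Lambda$ are negligible against $\eta^{-1/100}$. The relation $\prec$ absorbs logarithms and changes of norm on tensors of bounded order over $\mathbb R^r$.

When $m$ stubs remain, put $t=m/n$ and $t'=(m-2)/n$. For $s\ge t$ define
$$\mathbf W_t=t\mathbf W\mathbf A_t,\qquad \Phi_{s,t}=\frac ts\mathbf A_s^{-1}\mathbf A_t=\frac ts+\Big(1-\frac ts\Big)\mathbf J\mathbf W_t .$$
These maps and their adjoints preserve positive semidefiniteness. Direct calculation gives
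$$\begin{gathered}\Phi_{s,t}\Phi_{t,u}=\Phi_{s,u},\qquad \mathbf W_s\Phi_{s,t}=\mathbf W_t,\qquad -t\,\partial_t\mathbf W_t=\mathbf W_t\mathbf J\mathbf W_t-\mathbf W_t,\\ \Phi_{t,t'}=1+\tfrac2m(\mathbf J\mathbf W_t-1)+O(m^{-2}),\qquad \|\Phi_{s,t}\|\prec\frac ts+\frac t{t+\gamma}.\end{gathered}\tag{5}$$

### 5.3 The process

Let $m_1=n^{2/3+100\varepsilon}$, $m_2=n^{2/3+\varepsilon/2}$ and $m_3=n^{2/5}$, rounded to integers with the parity of $n$. Put $\ell=n/\min(m,m_1)$. The process has three stages, each with a bias $\theta$ and a norm scale $L$.

| Stage | Range | $\theta$ | $L$ |
|---|---|---|---|
| I | $m>m_1$ | $n^{110\varepsilon}$ | $(n\ell^{97})^{1/100}\approx n^{1/3-97\varepsilon}$ |
| II | $m_1\ge m>m_2$ | $0$ | $(n\ell^{97})^{1/100}$ |
| III | $m_2\ge m\ge m_3$ | $0$ | $m/\sqrt{n\gamma}$ |

Put $\vartheta=1+\theta$, $\hat m=\min(m,m_2)$ and $\zeta=n^{2/3}/\max(m,m_2)$. In all stages,
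$$n^{1/16}\le L\lesssim n^{1/3},\qquad \vartheta\Big(\frac L{\sqrt m}\Big)^{0.98}\lesssim\eta,\qquad L+\frac{\vartheta^2L^2}{\sqrt m}+\zeta\sqrt m\lesssim\eta\sqrt{\hat m}.\tag{6}$$

**The transition.** A pair $(a,b)$ is *forbidden* if $|X_{ab}|>1/(\Lambda\vartheta)$, if $|X_{ia}||X_{ib}|>1/\Lambda$ for some $i$, or if $a=b$. Choose an allowed pair with probability proportional to
$$1-\theta\operatorname{tr}(JX_{ab}),$$
and pass to the state $X'$ of Lemma 6. A prime denotes a value after this step.

**The reset.** Write $d_i=X_{ii}$ and $Y=\sum_id_i$. On reaching $m=m_1$, perform one additional operation:
$$X\longmapsto X+(1-\Theta)\frac{y_*-Y}{m-1},\qquad y_*=\max(\lambda_{\max}(Y),0).$$
This produces a larger state, with $Y=y_*1$.

**Regularity.** For dyadic $u\in[1/n,t]$, put
$$e_i^u=\big(X(\Phi_{t,u}1)X\big)_{ii}-\mathbf W_u1 .$$
For a family $x=(x_i)$ of matrices, put $\|x\|_q=(\sum_i|x_i|^q)^{1/q}$. A state is *regular* if the following hold.

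- **(a)** $|Y|\le\sqrt m$.
- **(b)** In stages I and II, $\|\mathbf W^X-\mathbf W_t\|\le\zeta$, and $\operatorname{Tr}(X^2)^{j/2}\le\Lambda n\ell^{j-3}$ for $3\le j\le100$. In stage III, $|X|^2\le\Lambda L^2$.
- **(c)** $\|d\|_2\le n^{1/200}$, $\|d\|_{100}\le\Lambda^{-1/2}$, and $\|e^u\|_2\le(\Lambda nu)^{1/2}$ for every $u$.

We stop at the first irregular state, or at $m_3$.

**Proposition 8.** *With probability $1-o(1)$, every state down to $m=m_3$ is regular.*

This proves Theorem 5. A regular final state has $|X|^4\le\Lambda^2n^{4/15}=o(m_3)$, so it is solvable by Lemma 7. Lemma 6 and monotonicity then solve the initial state.

Sections 6, 7 and 8 show, respectively, that stopping through a failure of (b), (a) or (c) has probability $o(1)$.

### 5.4 Estimates at a regular state

Put $\omega_i=1+\sum_j|X_{ij}|^2$. Then
$$\begin{gathered}\|X\|\lesssim L,\qquad \|\mathbf W^X-\mathbf W_t\|\lesssim\zeta,\qquad \|X_{ij}\|\le1+\Lambda^{-1/2},\\ \omega_i\lesssim L,\qquad \sum_i\omega_i\prec m,\qquad \sum_i\omega_i^2\prec\Lambda m .\end{gathered}\tag{7}$$
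The bounds on $X_{ij}$ and $\omega_i$ use $1+X\ge0$ and $(1+X)^2\le\|1+X\|(1+X)$. For the last bound, take $u\in(t/2,t]$ in (c) and note that $\Phi_{t,u}1\ge\frac12$.

A *word of length $l$* is a product $A=XZ_1X\cdots Z_{l-1}X$ with $r\times r$ matrices $\|Z_i\|\le1$. For rows, and likewise for columns,
$$\sum_bA_{ab}\prec1,\qquad \sum_b|A_{ab}|^2\lesssim L^{2l-2}\omega_a,\qquad A_{ab}\lesssim L^{l-2}\sqrt{\omega_a\omega_b}\quad(l\ge2).\tag{8}$$

Write $\operatorname{avg}$ for the uniform average over $I\times I$, and $\operatorname{avg}_b$ for the average over $b$. Write $\mathbb E$ for expectation over one step, and let $p_{ab}$ be the density of that step with respect to $\operatorname{avg}$. Then
$$p_{ab}=c\big(1-\theta\operatorname{tr}(JX_{ab})+\psi_{ab}+\psi'_{ab}\big).\tag{9}$$
Here $\psi$ accounts for the first forbidding rule, so $\psi_{ab}\lesssim\min(\vartheta|X_{ab}|,\vartheta^2|X_{ab}|^2)$. The matrix $\psi'$ accounts for the remaining forbidden pairs, and its entries are bounded by 2. By Markov's inequality and (7), it has $O(m)$ nonzero entries, with $O(L^2)$ in each row.

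Since $\sum_{a,b}\operatorname{tr}(JX_{ab})=mr$, we obtain $c=1+O(\vartheta^2/m)$ and
$$\begin{gathered}0\le p\le1+\Lambda^{-1/2},\qquad \operatorname{avg}(p-1)^2\lesssim\vartheta^2/m,\\ \max_a\operatorname{avg}_b(p_{ab}-1)^2\lesssim\eta^2,\qquad \|(p_{ab}-c)_{a,b}\|\lesssim\vartheta^2L+\sqrt m .\end{gathered}\tag{10}$$
The last estimate uses the Schur test for $\psi$ and the Hilbert–Schmidt norm for $\psi'$.

For allowed pairs, the Neumann series for $K$ gives
$$K_{ab}-J\prec|X_{ab}|+|d_a||d_b|,\qquad K_{aa}\prec|d_b|,\qquad K_{aa}-Jd_bJ\prec|X_{ab}|^2+|d_b|^2,\tag{11}$$
and the same with $a,b$ interchanged. Set $pK=0$ on forbidden pairs. Put $\sigma=|X_{ab}|+|d_a|+|d_b|$, so that $\operatorname{avg}\sigma^2\lesssim n^{1/100}/m$.

**Lemma 9.** *Let $A$ be a word of length $l\ge2$, and put $\bar A=\sum_aA_{aa}$. Then*
$$\mathbb E\operatorname{Tr}(KA_{EE})=\frac2{m^2}\operatorname{tr}(JYJ\bar A)+O\Big(\frac{\vartheta|A|}{m^{3/2}}+\frac{n^{1/100}L^{l-2}}m\Big).$$
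*The $L^2$ norm of $\operatorname{Tr}(KA_{EE})$ is $O\big(|A|/m+n^{1/200}L^{l-2}/\sqrt m\big)$.*

*Proof.* For the off-diagonal blocks, use $\operatorname{avg}A_{ba}\prec1/m$, the bound $\operatorname{avg}|pK_{ab}-J|^2\lesssim\vartheta^2/m$, and Cauchy–Schwarz. For the diagonal blocks, (7), (10) and (11) give
$$\operatorname{avg}\,\omega_a|pK_{aa}-Jd_bJ|\lesssim\operatorname{avg}\,\omega_a\big(|p-1||d_b|+|X_{ab}|^2+|d_b|^2\big)\lesssim n^{1/100}/m .$$
Now use (8). The $L^2$ bound follows from (8) and $K_{aa}\prec|d_b|$. ∎

## 6. Traces: condition (b)

Define $M_j(Z_1,\dots,Z_j)=\operatorname{Tr}(Z_1X\cdots Z_jX)$, with $\|Z_v\|\le1$. Write $\mu_j=\operatorname{Tr}(X^2)^{j/2}$. For $u<v$, let $A^{uv}=XZ_{u+1}X\cdots Z_vX$, and let $A^{vu}$ be the complementary word, with indices read cyclically.

**Lemma 10.** *At a regular state in stage I or II, for $2\le j\le100$,*
$$\mathbb E(M_j'-M_j)=-\frac{2j}mM_j+\frac2{m^2}\sum_{u<v}\operatorname{tr}\big(J\bar A^{uv}J\bar A^{vu}\big)+O(\mathcal E_j/m),$$
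*and $\mathbb E|M_j'-M_j|^2\lesssim\mathcal E_j^2/m$, where*
$$\mathcal E_j=\frac{\vartheta|X^{j+1}|+\mu_{j+1}}{\sqrt m}+n^{1/100}\sqrt m\,L^{j-2}+\mathbf 1_{j\ge4}\,mL^{j-4}.$$

*Proof.* Let $Z^E$ be $Z$ restricted to the two stubs of $E$, and let $\Xi=X_{\cdot E}KX_{E\cdot}$. Then
$$M_j'=\operatorname{Tr}\prod_{v=1}^j(Z_v-Z_v^E)(X+\Xi).$$
Consider a term of the expansion with $z$ factors $Z_v^E$ and $k$ factors $\Xi$, where $z+k\ge1$. It is a trace over $E$ in which $z+k$ *marks*, each a $Z_v$ or a $K$, alternate with $z+k$ *segments* $A_{EE}$. The words $A$ have total length $j+k$. Call a segment *long* if its length is at least 2. A segment between two marks $K$ is long.

Divide each segment of length $l$ by $L^{l-1}$. This extracts a factor $L^{j-z}$. By (7) and (8), the normalized segments have these properties:

- every entry is $O(1)$;
- the $(i,i')$ entry of a long segment is $O(\sqrt{\omega_i\omega_{i'}}/L)$;
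- off-diagonal entries, and all entries of segments of length one, have mean square $O(n^{1/100}/m)$. We call these entries *small*.

*One mark.* The terms with $(z,k)=(1,0)$ have $L^2$ norm $O(L^{j-2})$. By (10), their total mean is $-2jM_j/m+O(\vartheta L^{j-2}/\sqrt m)$. The terms with $(z,k)=(0,1)$ are errors of the stated size, by Lemma 9, condition (a), and Hölder's inequality for Schatten norms.

*Size of the other terms.* Let $z+k\ge2$. If $z\ge1$, then either $z\ge2$ or some segment is long. So the term is $O(L^{j-2}(\omega_a+\omega_b))$. If $z=0$, use
$$|\Xi|\prec\xi:=\sqrt{\omega_a\omega_b}+|d_b|\omega_a+|d_a|\omega_b\lesssim L,\qquad \operatorname{avg}\xi^4\lesssim n^{1/100}.$$
The term is then $O(L^{j-2}\xi^2)$. This proves the second moment bound.

Replacing $K$ by $P$ changes $K$ by $O(\sigma)$, and changes $\Xi$ by $O(\sigma\sqrt{\omega_a\omega_b}+|d_b|\omega_a+|d_a|\omega_b)$. So it changes the mean of each term by $O(n^{1/100}L^{j-2}/\sqrt m)$. The resulting expressions are $O(L^{j-2}\omega_a\omega_b)$ for all $(a,b)$, including formally $a=b$. By (10), we may then replace $\mathbb E$ by $\operatorname{avg}$ at no greater cost.

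*Means of the other terms.* Expand the trace over the two sites $a,b$. Each mark $P$ changes the site, and each mark $Z_v$ preserves it. There are five cases.

1. *$z\ge1$ and some entry is small.* If $z\ge2$, the mean is $O(n^{1/100}L^{j-2}/\sqrt m)$. If $z=1$, there is a second entry, which is long or small. Cauchy–Schwarz gives the same bound.

2. *$z=0$ and exactly one entry is off-diagonal.* Then $k$ is odd and at least 3, so there are long diagonal entries at both sites. The same bound follows.

3. *$z=0$, $k\ge3$, and at least two entries are off-diagonal.* Bound a third entry by $O((\omega_a+\omega_b)/L)$. The row and column bounds (8) give $O(L^{j-1}\sum_a\omega_a^2/m^2)=O(L^{j-1}/m)$.

4. *$z=0$, $k=2$, and both entries are off-diagonal.* The mean is $O(|A^{uv}||A^{vu}|/m^2)$. By Hölder's inequality and log-convexity of moments, this is $O(|X||X^{j+1}|/m^2)=O(|X^{j+1}|/m^{3/2})$.

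5. *All entries are long and diagonal.* Then $k$ is even and $2z+k\le j$. The case $(z,k)=(0,2)$ gives the displayed main term. Otherwise $j\ge4$. If $k=0$, keep two entries. If $z\ge1$ and $k\ge2$, keep three entries, not all at one site. If $z=0$ and $k\ge4$, keep two entries at each site. In each case $\operatorname{avg}\omega_a^2\omega_b^2\lesssim1$ gives $O(L^{j-4})$. ∎

### Summing the errors

We use the following principle here and in Section 7. Suppose a $j$-linear form satisfies
$$M'=M\circ\Phi_{t,t'}^{\otimes j}+\text{source}+\text{error},$$
where at regular states the error has mean $O(\mathcal E/m)$ and variance $O(\mathcal E^2/m)$. Split each stage into logarithmically many blocks on which $m$ varies by at most a factor 2. Our bounds $\mathcal E$ will be deterministic and of constant order on each block.

By Doob's inequality, with probability $1-o(1)$, all partial sums of errors within a block are $O(\mathcal E)$, up to and including the stopping time. The map $\Phi_{s,t}$ is affine in $1/s$. Summation by parts therefore shows that the errors from a block near time $s$ contribute
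$$O\Big(\mathcal E\cdot\big(\tfrac ts+\tfrac t{t+\gamma}\big)^j\Big)=O(\mathcal E)\tag{12}$$
to $M$ at any later time $t$.

Initially $M_j$ differs from its value at $X^\circ$ by at most $R^Cn\kappa$. The reset has operator norm $O(m^{-1/2})$. It changes $M_2$ by $O(\sqrt m)$, and changes $M_j$ by $O(m^{-1/2}n\ell^{j-3})$ for $j\ge3$. These changes are smaller than the errors below.

**The case $j=2$.** The form $M_2$ represents $m\mathbf W^X$, and its main drift is $2\mathbf W^X\mathbf J\mathbf W^X-4\mathbf W^X$. By (5), $m\mathbf W_t$ obeys the same equation up to $O(1/m)$ per step. Linearizing, the difference $m(\mathbf W^X-\mathbf W_t)$ evolves by $\Phi^{\otimes2}$ with no source. Its error scale is
$$\mathcal E_2+m\zeta^2\lesssim\vartheta L^2+n/\sqrt m+n^{0.51}+m\zeta^2\lesssim n^{2/3-\varepsilon/4}.$$
Thus $m\|\mathbf W^X-\mathbf W_t\|=o(n^{2/3})$ down to $m=m_2$, as required. In particular, at $m=m_2$,
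$$|X|^2\prec m_2^2/(n\gamma).\tag{13}$$

**The case $j\ge3$.** In Lemma 10, the $j$ cyclically adjacent pairs $u,v$ give
$$\frac2m\sum_vM_j(\dots,\mathbf J\mathbf W^XZ_v,\dots).$$
Together with the term $-2jM_j/m$, this is evolution by $\Phi^{\otimes j}$, up to $O(\zeta|M_j|/m)$. The other pairs give a source $\prec m^{-2}\sum_{i=3}^{j-1}|M_i||M_{j+2-i}|$.

We have $|X^{j+1}|\le\mu_{j+1}\lesssim L\mu_j$, and $\ell\gtrsim n^{1/3-100\varepsilon}$. So the error scale is
$$O\Big(\big(\vartheta L/\sqrt m+\zeta+n^{-1/10}\big)\,n\ell^{j-3}\Big)=O(\eta\,n\ell^{j-3}).$$
Since $n/m\le\ell$ and $\ell$ never decreases, induction on $j$ gives $M_j\prec n\ell^{j-3}$. Because $X\ge-1$, we have $\mu_j\le\operatorname{Tr}X^j+2mr$. So the remaining bounds in (b) hold in stages I and II.

For $j=3$ there is no source, and in stage I the relative error is $O(n^{-37\varepsilon})$. Define $T(Z_1,Z_2,Z_3)=n^{-1}\operatorname{Tr}(Z_1X^\circ Z_2X^\circ Z_3X^\circ)$. Throughout stage I,
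$$M_3=n\,T\circ(t\mathbf A_t)^{\otimes3}+O(n^{1-37\varepsilon}).\tag{14}$$

**Stage III.** Put $w_a=\omega_a-1$. Expanding the square gives
$$|X'|^2=|X|^2-2(w_a+w_b)+2\operatorname{Tr}\big(K(X^3)_{EE}\big)+O\big(\sigma^2+\sigma(w_a+w_b)+w_aw_b+|d_b|^2w_a^2+|d_a|^2w_b^2\big).$$
Here $\operatorname{avg}w_a\lesssim L^2/m$ and $\operatorname{avg}w_a^2\lesssim\min(1,L^3/m)$. So the last term has mean $O(n^{1/200}L^{3/2}/m+L^4/m^2)$. By Lemma 9, the trace term has mean $O(L^3/m^{3/2}+n^{1/100}L/m)$. Using (6) and (10),
$$\mathbb E|X'|^2\le(1-4/m)|X|^2+O(\eta L^2/m).$$
Since $L$ is proportional to $m$, the ratio $|X|^2/L^2$ has upward drift $O(\eta/m)$. It starts at $\prec1$ by (13). Markov's inequality for the stopped process shows that it exceeds $\Lambda$ with probability $o(1)$.

## 7. The bias: condition (a)

Initially $Y\approx n\kappa$, which exceeds $\sqrt{m_2}$. The purpose of the bias is to remove this excess.

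For a trilinear form $M$ and a linear map $\mathbf K$ on matrices, define
$$M[Z;\mathbf K]=\sum_UM\big(Z,U,(\mathbf KU)^T\big),$$
where $U$ ranges over any orthonormal basis of the $r\times r$ matrices. Let $Z$ be symmetric with $|Z|=1$, and put $S=XZX$. Using matrix units as the basis gives
$$\sum_{a,b}\operatorname{tr}(JX_{ab})\operatorname{tr}(JS_{ab})=M_3[Z;\mathbf J].$$

In one step,
$$\langle Y'-Y,Z\rangle=-\langle d_a+d_b,Z\rangle+\operatorname{Tr}(KS_{EE})+O(\sigma^2).$$
Repeat the proof of Lemma 9, now inserting (9) into the off-diagonal term. Since $|S|\lesssim L\sqrt m$, the contributions of $K_{ab}-J$ and of $\psi'$ are $O(L/m)$. The contribution of $\psi$ is
$$O\Big(\frac{\vartheta^2}{m^2}\sum_{a,b}|X_{ab}|^2\sqrt{\omega_a\omega_b}\Big)=O(\vartheta^2/m).$$
Hence, in all stages,
$$\mathbb E\langle Y',Z\rangle=\langle Y,\Phi_{t,t'}Z\rangle-\frac{2\theta}{m^2}M_3[Z;\mathbf J]+O\Big(\frac{L+\zeta\sqrt m}m\Big),\tag{15}$$
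and the variance of the step is $O(L^2/m)$.

Define the self-adjoint map
$$\mathbf K_t=\mathbf A_t\mathbf J=\big(\mathbf J-(1-t)\mathbf W\big)^{-1}.$$
It satisfies
$$\mathbf A_s\mathbf J\mathbf A_s^*=\mathbf K_s\mathbf J\mathbf K_s=-\partial_s\big((1-s)\mathbf K_s\big).$$
Insert (14) into (15) and sum using (12). The source terms form a Riemann sum for the integral of this derivative. Up to the reset we obtain
$$\langle Y,Z\rangle=n\kappa\operatorname{tr}Q-\theta(1-t)\,T[Q;\mathbf K_t]+O(n^{1/3}),\qquad Q=t\mathbf A_tZ.\tag{16}$$
Here $\theta/t\lesssim n^{1/3+10\varepsilon}$, so the error in (14) contributes only $O(n^{1/3-27\varepsilon})$. In particular $Y\lesssim n^{1/3+10\varepsilon}$, and (a) holds up to the reset.

**Lemma 11.** *Let $t=m_1/n$, $Z\ge0$ and $|Z|=1$. Then $T[Q;\mathbf K_t]\ge-R^C$. If $|Q|\ge n^{-3\varepsilon}$, then $T[Q;\mathbf K_t]\ge R^{-C}|Q|^3/t$.*

*Proof.* The matrix $Q$ is positive semidefinite, $Q\prec1$, and $\mathbf WQ-\mathbf JQ\prec t$.

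*Step 1: $\mathbf K_s\ge-R^2$ for all $s\in[0,1]$.* Since $X^\circ$ has zero diagonal blocks,
$$\langle U,(1+\mathbf W)U\rangle=n^{-1}\operatorname{Tr}\big(U^T(1+X^\circ)U(1+X^\circ)\big)\ge R^{-2}|U|^2 .$$
So the form $\mathbf J-(1-s)\mathbf W$ is at most $-R^{-2}$ on the $(-1)$-eigenspace of $\mathbf J$. It is invertible for all $s$, so it has the same inertia as $\mathbf J$. By min–max, all its negative eigenvalues are at most $-R^{-2}$.

*Step 2: positivity of $T$.* Let $\mathbf K_tU=\mu U$ with $|U|=1$. Then $|\mu|\le R/t$ and $\mathbf WU-\mathbf JU\prec1/|\mu|$. Put $b_U=\langle\mathbf JQ,UU^T\rangle\ge0$, and consider the block matrix $N=X^\circ U-JUJ$. Expanding, up to errors $\prec1/|\mu|$,
$$n^{-1}\operatorname{Tr}(QNN^T)=2b_U,\qquad n^{-1}\operatorname{Tr}(QNX^\circ N^T)=T(Q,U,U^T)-2b_U .$$
Add these identities and use $1+X^\circ\ge R^{-1}$. For $\mu>0$ this gives
$$\mu\,T(Q,U,U^T)\ge|\mu|b_U/R-R^C .$$
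The same inequality is trivial for $\mu<0$, by Step 1.

Sum over an orthonormal eigenbasis, and use $|\mu|\ge t\mu^2/R$. The matrix $\sum_U\mu^2UU^T=\sum_U(\mathbf K_tU)(\mathbf K_tU)^T$ is independent of the orthonormal basis. Choosing a basis containing $\mathbf JZ$ shows that it is at least $Q^2/t^2$. Therefore
$$T[Q;\mathbf K_t]\ge\frac{\langle\mathbf JQ,Q^2\rangle}{R^2t}-R^C .$$
This proves the first claim.

*Step 3: $Q$ overlaps $\mathbf JQ$.* Take $s=\sqrt t$. Then
$$s\mathbf K_s\mathbf JQ-Q=(1-s)\mathbf A_s(\mathbf{JW}Q-Q)\prec s .$$
The spectrum of $\mathbf K_s$ lies in $[-R^2,R/s]$, so $\mathbf K_s\ge s\mathbf K_s^2/R-2R^2$. Testing on $\mathbf JQ$ and multiplying by $s$ gives
$$\langle\mathbf JQ,Q\rangle\ge|Q|^2/R-R^Cs .$$
By Cauchy–Schwarz, $\langle\mathbf JQ,Q^2\rangle\ge\langle\mathbf JQ,Q\rangle^2/\operatorname{tr}Q$. If $|Q|\ge n^{-3\varepsilon}$, this is at least $R^{-C}|Q|^3$. ∎

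Apply (16) at $m=m_1$ with $Z\ge0$. If $|Q|\le n^{-3\varepsilon}$, the right side is at most $O(n^{1/3})$. Otherwise the bias term is at most $-R^{-C}n^{1/3+4\varepsilon}|Q|$, which outweighs $n\kappa\operatorname{tr}Q$. Hence $y_*\lesssim n^{1/3}$, and after the reset $Y\lesssim\eta\sqrt{m_2}$.

From then on $\theta=0$, and by (6) the error scale in (15) is $O(\eta\sqrt{\hat m})$. Since $m_2\le n\gamma$, the propagation factor in (12) is at most $2\hat m(t)/\hat m(s)$. It follows that $Y\lesssim\eta\sqrt{\hat m}$ at all later times. So (a) holds.

## 8. Diagonal blocks and rows: condition (c)

Let $x$ be one of the families in (c), with exponent $q\in\{2,100\}$ and threshold $B$. Its entries are symmetric. For $i\notin E$ we will write
$$x_i'-x_i=\Delta_i=\tau_i+\nu_i,\qquad \tau_i=X_{ia}(\mathbf Jx_b)X_{ai}+X_{ib}(\mathbf Jx_a)X_{bi}.$$
We use the same formulas to define $\Delta_i,\tau_i,\nu_i$ for $i\in E$. For a random family $y$, put $[y]=(m\,\mathbb E\|y\|_q^q)^{1/q}$.

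**Lemma 12.** *At a regular state,*
$$[\nu]\prec\Lambda^{-1/4}B,\qquad m\|\mathbb E\Delta\|_q\lesssim\eta B .$$
*If $q=100$, then also $\big\|\big((m\,\mathbb E|\Delta_i|^2)^{1/2}\big)_i\big\|_q\lesssim\eta B$.*

*Proof for $x=d$.* Here $\Delta_i=X_{iE}KX_{Ei}$. By (11),
$$\nu_i\prec|X_{ia}||X_{ib}|+|X_{ia}|^2\big(|X_{ab}|^2+|d_b|^2\big)+|X_{ib}|^2\big(|X_{ab}|^2+|d_a|^2\big).$$
The forbidding rules, the bound $|d_i|\le\Lambda^{-1/2}$, and (7) give $[\nu]^q\prec\Lambda^{3-q}+\Lambda^{-q/2}B^q$. This suffices for both values of $q$.

Next,
$$m\,\mathbb E\Delta_i\lesssim\frac{\vartheta\omega_i}{\sqrt m}+\frac{n^{1/200}}{\sqrt m}\min\big(\eta\omega_i,\ \vartheta\sqrt{\omega_i}\big).$$
The first term covers the off-diagonal blocks of $K$, as in Lemma 9. It also covers the uniform average of $Jd_bJ$, by (a), and the remainder in (11). The second term bounds $m\operatorname{avg}|p-1||X_{ia}|^2|d_b|$, using either of the two mean square bounds in (10).

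For $q=2$, use the first entry of the minimum to get $O(\vartheta+\eta B)=O(\eta B)$. For $q=100$, use the second entry and $\|\omega\|_{100}\lesssim m^{0.01}L^{0.98}$. This gives $O\big(\vartheta(L/\sqrt m)^{0.98}+\vartheta n^{1/200}m^{-0.24}\big)=O(\eta B)$.

Finally, $m\,\mathbb E|\Delta_i|^2\lesssim(\omega_i^2+n^{1/100}\omega_i)/m\lesssim L\omega_i/m$. The last claim follows from (6) and (7).

*Proof for $x=e^u$, where $u\le t'$.* Put $Z=\Phi_{t,u}1$, $Z'=\Phi_{t',u}1$ and $H=\mathbf J\mathbf W_u1-Z'$. Then $Z=Z'+2H/m$ and $H\prec u/t$. Let $z=|Z|+|Z'|+|H|$. By (5), $z\prec\min(1,nu/\hat m)$, so
$$m|H|^2+\hat m z^2\prec nu=B^2/\Lambda.\tag{17}$$

Let $S=XZ'X$. Using $1+KX_{EE}=KP$, one obtains the exact identity
$$(X'Z'X')_{ii}=S_{ii}+X_{iE}KS_{Ei}+S_{iE}KX_{Ei}+X_{iE}K(S_{EE}-PZ'P)KX_{Ei}.$$
Hence $\nu_i=g_i+f_i+f_i^T+X_{iE}DX_{Ei}$, where
$$g_i=X_{ia}HX_{ai}+X_{ib}HX_{bi}-\tfrac2m(XHX)_{ii},\qquad f_i=X_{iE}KS_{Ei},$$
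and, by (11), the matrix $D$ satisfies
$$\begin{aligned}D_{aa}&\prec z\big(|X_{ab}|+|d_a||d_b|+m^{-1}\big)\omega_b+z|d_b|^2\omega_a+|d_b||S_{ab}|,\\ D_{ab}&\prec|S_{ab}|+z\big(|d_b|\omega_a+|d_a|\omega_b\big),\end{aligned}$$
together with the symmetric bounds. We estimate the terms in turn, using (7), (8) and (10).

- **The term $g$.** We have $[g]^2\prec m|H|^2$. Its uniform mean is zero, so $m\|\mathbb Eg\|_2\lesssim\eta\sqrt m\,|H|$.

- **The term $\tau$.** Since $\operatorname{avg}_be_b^u=(\mathbf W^X-\mathbf W_t)Z$, we get $m\|\mathbb E\tau\|_2\lesssim\zeta\sqrt m\,z+\eta B$.

- **The term with $D$.** Its squared $[\cdot]$-norm is $\lesssim m\,\mathbb E(\omega_a+\omega_b)|D|^2\lesssim L^2z^2$. Both $\max_a\operatorname{avg}_bp|D_{aa}|$ and $(\mathbb E|D_{ab}|^2)^{1/2}$ are $O(Lz/\sqrt m)$. So $m$ times its mean at $i$ is $O(\omega_iLz/\sqrt m)$, which has $\ell^2$ norm $O(Lz)$.

- **The off-diagonal part of $f$.** The family $X_{ia}K_{ab}S_{bi}$ has $[\cdot]$-norm $O(Lz)$. The block matrix $(pK_{ab}-cJ)_{a,b}$ has operator norm $O(\vartheta^2L+\sqrt m)$, and the constant part $cJ$ is handled by the row sums. So $m$ times the mean has $\ell^2$ norm $O\big((\vartheta^2L^2/\sqrt m+L)z\big)$.

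- **The diagonal part of $f$.** Consider $X_{ia}K_{aa}S_{ai}$. We have
$$m\operatorname{avg}\sum_i|d_b|^2|X_{ia}|^2|S_{ai}|^2\lesssim n^{1/100}Lz^2,$$
which bounds its squared $[\cdot]$-norm. For the mean, write $pK_{aa}=Jd_bJ+p(K_{aa}-Jd_bJ)+(p-1)Jd_bJ$. The first two parts have $b$-average $O(m^{-1/2})$, and $\sum_a|X_{ia}||S_{ai}|\lesssim L\omega_iz$. So they contribute $O(Lz)$ to $m\|\mathbb Ef\|_2$. By Cauchy–Schwarz and the last display, the third part contributes $O(\vartheta n^{1/200}\sqrt L\,z)=O(Lz)$.

The lemma now follows from (6) and (17). ∎

### A matrix Lyapunov function

Put $\phi(x)=|x|^{q-2}x^2$ and $V=\sum_i\phi(x_i)$. Then $V\ge0$ and $\operatorname{tr}V=\|x\|_q^q$. We claim that at a regular state
$$\mathbb EV'\le\Phi_{t,t'}^*V+\frac{R^C\Lambda^{-1/4}B^q}m\,1.\tag{18}$$
Call a term *negligible* if its mean fits into this error. Since $\phi$ is a homogeneous polynomial of degree $q$,
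$$V'-V=-\phi(x_a)-\phi(x_b)+\sum_{i\notin E}\Big(D\phi(x_i)\Delta_i+\phi(\Delta_i)+O\big(\textstyle\sum_{2\le l<q}|x_i|^{q-l}|\Delta_i|^l\big)\Big).$$
By (7), $[\tau]\prec B$.

*The intermediate terms* occur only for $q=100$. We have $m\,\mathbb E\sum_i|x_i|^{q-2}|\Delta_i|^2\lesssim\eta^2B^q$ by Lemma 12, and $[\Delta]\prec B$. Hölder's inequality bounds their mean by $O(\eta^{1/49}B^q/m)$, so they are negligible.

*The linear term* is negligible by Lemma 12 if it is summed over all $i$. The summands with $i\in E$ are also negligible. For $\nu$ this follows from Hölder's inequality and the bound on $[\nu]$. For $\tau$, use $\tau_a,\tau_b\prec\Lambda^{-1}(|x_a|+|x_b|)$ on allowed pairs.

*The term $\phi(\Delta_i)$* may be replaced by $\phi(\tau_i)$, again by Hölder's inequality. The cross terms between the two summands of $\tau_i$ are $O\big(|X_{ia}|^2|X_{ib}|^2(|x_a|^q+|x_b|^q)\big)$. Their total mean is $O(L^2B^q/m^2)$, which is negligible. For each summand,
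$$\phi\big(X_{ia}(\mathbf Jx_b)X_{ai}\big)\le\|X_{ia}\|^{2q-2}\,X_{ia}\big(\mathbf J\phi(x_b)\big)X_{ai}.$$
By (7) and (10), these terms have total mean at most $\frac2m\mathbf W_t\mathbf JV$, up to a negligible error.

Finally, the mean of $\phi(x_a)+\phi(x_b)$ is $\frac2mV$, up to a negligible error. Together with (5), this proves (18).

The initial values satisfy $d_i\prec\kappa$ and $e_i^u\prec\kappa|Z|$. The reset changes $d_i$ by $\prec m^{-1/2}$ and $e_i^u$ by $\prec m^{-1/2}|Z|$. Each therefore contributes $\prec\Lambda^{-1/4}B^q$ to $V$.

Let $v_t$ be the expectation of $V$ times the indicator that the process reaches time $t$. The maps $\Phi^*$ preserve positivity, and their products have norm $\prec1$. Iterating (18) gives $\operatorname{tr}v_t\prec\Lambda^{-1/4}B^q$ for every $t$.

By (18), the upward drift of $\operatorname{tr}V$ is $\prec(\operatorname{tr}V+\Lambda^{-1/4}B^q)/m$. Summing over the steps, the stopped value of $\operatorname{tr}V$ also has expectation $\prec\Lambda^{-1/4}B^q$. Markov's inequality and a union bound over the logarithmically many families show that (c) fails with probability $o(1)$.

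This proves Proposition 8, and with it Theorems 5, 3, 1 and 2. ∎
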